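\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\term}{\mathcal{T}}
\newcommand{\dF}{\delta_F}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Fr}{Fr\'echet}

\title{Discrete \Fr\ Distance Under Translation:\\ Tight Bounds in Every Dimension via Two-Dimensional Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

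\begin{document}
\maketitle

\begin{abstract}
The discrete \Fr\ distance under translation compares two polygonal curves regardless of where they are located. For curves of length $n$ in the plane, Bringmann, K\"unnemann, and Nusser gave an $\tOh(n^{14/3})$-time algorithm and a lower bound of $n^{4-o(1)}$ under the Strong Exponential Time Hypothesis. We close this gap and determine the exponent in every fixed dimension.

First, for curves of lengths $n$ and $m$ in $\RR^d$, $d\ge 2$, we compute the distance in expected time $\Oh((nm)^d)$ and in deterministic time $\Oh((nm)^d\log(nm))$. In the plane this is $\Oh(n^4)$ expected time. The main tool is a linear-size representation of grid reachability by a two-dimensional partial order, which can be compressed again and again. It solves offline dynamic reachability in the directed $n\times n$ grid in amortized time $\Oh(\log^2 n)$ per update, improving on $\tOh(n^{2/3})$. Second, we prove a matching conditional lower bound of $(nm)^{d-o(1)}$ for every $d\ge2$.
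\end{abstract}

\section{Introduction}

\paragraph{\Fr\ distance.}
Two walkers follow the vertex sequences of curves $\pi$ and $\sigma$, and in each step one or both of them advance to the next vertex. The \emph{discrete \Fr\ distance} $\dF(\pi,\sigma)$ is the smallest $\delta$ for which they can reach the ends while staying within distance $\delta$. For curves of length $n$, dynamic programming computes it in time $\Oh(n^2)$~\cite{EM94}, and logarithmic factors can be saved~\cite{ABKS14,CH26}. The Strong Exponential Time Hypothesis (SETH) excludes time $\Oh(n^{2-\eps})$~\cite{Bri14}, even on the line~\cite{BM16}.

\paragraph{\Fr\ distance under translation.}
When only the shapes of the curves matter, one minimizes $\dF(\pi,\sigma+\tau)$ over all translations $\tau$. In the plane, Jiang, Xu, and Zhu~\cite{JXZ08} computed this minimum in time $\tOh(n^6)$,\footnote{The notation $\tOh$ suppresses polylogarithmic factors.} and Ben Avraham, Kaplan, and Sharir~\cite{BKS15} in time $\tOh(n^5)$. Bringmann, K\"unnemann, and Nusser~\cite{BKN21} reached $\Oh(n^{14/3}\log^3 n)$ and showed that SETH implies a lower bound of $n^{4-o(1)}$. They asked to close the gap, and to find strong lower bounds in other dimensions. On the line, their method gives time $\Oh(n^{8/3}\log^3 n)$, as noted in~\cite{BCD25}. We know of no later improvement. In particular, Karczmarz and W\l odarczyk~\cite{KW26} recently named an $n^{4+o(1)}$-time algorithm as a motivation for further work on dynamic planar reachability.

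\paragraph{Our contribution.}
We answer both questions. The algorithm needs no general position assumption.

\begin{thm}\label{thm:upper}
Fix $d\ge2$. The discrete \Fr\ distance under translation of curves of lengths $n$ and $m$ in $\RR^d$ can be computed by a Las Vegas algorithm in expected time $\Oh((nm)^d)$, and deterministically in time $\Oh((nm)^d\log(nm))$. For $d=1$, both bounds hold with an additional factor $\log^2(nm)$.
\end{thm}

For planar curves of length $n$, the running time thus drops from $\tOh(n^{4.66\ldots})$ to $\Oh(n^4)$ in expectation and $\Oh(n^4\log n)$ in the worst case. Our second result shows that the exponent is optimal in higher dimensions as well, and for curves of different lengths.

\begin{thm}\label{thm:lower}
Fix $d\ge2$, $0<\nu\le1$, and $\eps>0$. Unless the $2d$-OV Hypothesis, and with it SETH, fails, no algorithm computes the discrete \Fr\ distance under translation of curves of lengths $n$ and $m=\lceil n^\nu\rceil$ in $\RR^d$ in time $\Oh((nm)^{d-\eps})$.
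\end{thm}

The case $d=2$, $\nu=1$ is the lower bound of~\cite{BKN21}. The case $d=1$, $\nu=1$ follows easily from~\cite{BM16}; see Remark~\ref{rem:line}. So for curves of length $n$ the complexity is $n^{2d\pm o(1)}$ in every fixed dimension $d$, assuming SETH.

\subsection{Technical Overview}

\paragraph{Previous algorithms.}
Fix a threshold $\delta$. The translations that bring $\sigma_j$ within distance $\delta$ of $\pi_i$ form a disk, and the $n^2$ disks have an arrangement of size $\Oh(n^4)$. Each translation determines a set of \emph{blocked} positions $(i,j)$, and we must decide whether a monotone path from $(1,1)$ to $(n,n)$ avoids them. A walk through the arrangement changes one position at a time~\cite{BKS15}, and all changes can be listed beforehand~\cite{BKN21}. This leads to the following problem.

\medskip
\noindent\emph{Offline Dynamic Grid Reachability}: The input is a set of blocked positions of the $n\times n$ grid and a list of $U$ updates, each blocking or unblocking one position. For every update, report whether afterwards $(n,n)$ can be reached from $(1,1)$ through unblocked positions, using steps $(1,0)$, $(0,1)$, and $(1,1)$.
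\medskip

The algorithm of~\cite{BKN21} spends amortized time $\tOh(n^{2/3})$ per update. It cuts the updates into chunks and, for each chunk, stores succinctly how the positions touched by the chunk, its \emph{terminals}, reach one another.

\paragraph{Intuition.}
One would like to apply this compression recursively to smaller and smaller chunks. That requires a representation for $k$ terminals that can be updated and restricted to fewer terminals in time $\tOh(k)$, without looking at the grid again. Planar graphs are not a promising choice, since a planar digraph preserving reachability among $k$ terminals of a planar digraph may need $\Omega(k^2)$ vertices~\cite{KW26}.

We represent the obstructions to a path instead. A monotone path splits the faces of the grid into those to its upper left and those to its lower right. If one face is on the upper left side, then certain other faces must be as well, and these implications form a dominance order in the plane. Blocking a position forces two comparable faces onto the same side, so it adds the reverse of an implication that is already present. The key fact is that \emph{reversing comparabilities in a two-dimensional order, and closing transitively, gives a two-dimensional order again} (Lemma~\ref{lem:reverse}). Hence everything that matters about $k$ terminals is recorded by $2k$ points in the plane, however complicated the rest of the grid is.

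\paragraph{Our algorithm.}
We call this point set a \emph{sketch}. After blocking any set of terminals, the new sketch can be computed from the old one in time $\Oh(k\log k)$. Divide and conquer over the update sequence then gives the following.

\begin{thm}\label{thm:offline}
Offline Dynamic Grid Reachability can be solved deterministically in time $\Oh(n^2\log n+U\log^2 n)$.
\end{thm}

Together with the reduction in~\cite{BKN21}, this already yields time $\tOh(n^4)$ in the plane. To remove the logarithms, we recurse on regions of the translation space instead of intervals of time. A region crossed by $k$ circles needs a sketch with only $\Oh(k)$ terminals, and a hierarchical cutting has $\Oh(n^4/k^2)$ such regions at the corresponding level. The costs $\Oh(n^4\log k/k)$ of the levels sum to $\Oh(n^4)$. Higher dimensions reduce to the plane. Chan's randomized technique~\cite{Chan99} then turns the decision procedure into an optimization algorithm at constant overhead.

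\paragraph{Conditional lower bound.}
As in~\cite{BKN21}, each degree of freedom of the translation selects two vectors of an Orthogonal Vectors instance, and the curves are assembled from translation, equality, and OR gadgets. The new point is that the $d$ directions in which we measure the translation need only be linearly independent. We choose them almost parallel. All equality gadgets are then small perturbations of a single planar configuration, and one simple OR gadget serves every dimension.

\subsection{Further related work}

\paragraph{On dynamic planar reachability.}
For plane digraphs with $N$ vertices, Diks and Sankowski~\cite{DS07} achieve time $\tOh(\sqrt N)$ per operation online. Karczmarz and W\l odarczyk~\cite{KW26} achieve $\tOh(N^{0.49})$ offline. Theorem~\ref{thm:offline} concerns only corner-to-corner reachability in the grid and does not improve these general bounds. Recursing on an offline update sequence while compressing the graph is a standard scheme, used for instance by Eppstein~\cite{Epp94}.

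\paragraph{On two-dimensional orders.}
We use the characterization of orders of dimension two by Dushnik and Miller~\cite{DM41}. Planar lattices have dimension at most two~\cite{BFR72}, so reachability in planar $st$-graphs is described by two linear orders~\cite{Kam75}, which Tamassia and Preparata~\cite{TP90} maintain dynamically. This fact, applied to the dual of the grid, is the idea behind our sketches. Closure computations for monotone paths among rectangular obstacles also occur in the study of locked transactions~\cite{LP81}. The existence part of Lemma~\ref{lem:reverse} is elementary and may be known, although we have not found it in the literature.

\paragraph{On the continuous \Fr\ distance.}
Buchin et al.~\cite{BBH25} decide the continuous \Fr\ distance under translation in the plane in time $\tOh(n^{6+4/3})$. Blank et al.~\cite{BCD25} compute it on the line in time $\tOh(n^{2+2/3})$. The factors $n^{4/3}$ and $n^{2/3}$ are the cost per update of Offline Dynamic Grid Reachability, and Theorem~\ref{thm:offline} makes this cost polylogarithmic. We do not revisit the other steps of those algorithms.

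\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the results we cite. Section~\ref{sec:algo} derives Theorems~\ref{thm:upper} and~\ref{thm:offline} from the properties of sketches, which are established in Section~\ref{sec:ds}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. The dimension $d$ is a constant. We work on the real RAM, with the usual convention that algebraic operations on a constant number of polynomials of constant degree take constant time.

\subsection{Curves, Traversals, and \Fr\ distances}

Let $\pi=(\pi_1,\dots,\pi_n)$ and $\sigma=(\sigma_1,\dots,\sigma_m)$ be sequences of points in $\RR^d$. The elements of $G=[n]\times[m]$ are \emph{positions}, and $(1,1)$ and $(n,m)$ are the \emph{corners}. Put $N=nm$ and assume $N\ge2$. A \emph{traversal} is a sequence of positions from $(1,1)$ to $(n,m)$ with steps $(1,0)$, $(0,1)$, or $(1,1)$. A set $X\subseteq G$ is \emph{passable} if some traversal avoids it.

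For $c=(i,j)$ let $q_c=\pi_i-\sigma_j$. With $P$ ranging over traversals and $\|\cdot\|$ the Euclidean norm,
\[
\dF(\pi,\sigma+\tau)=\min_P\max_{c\in P}\|q_c-\tau\|,
\qquad
\delta^*=\min_{\tau\in\RR^d}\dF(\pi,\sigma+\tau).
\]
Our goal is to compute $\delta^*$. It is the radius of the smallest ball enclosing $\{q_c: c\in P\}$, minimized over $P$.

\subsection{Hardness Assumptions}

An instance of $k$-OV consists of lists $V_1,\dots,V_k$ of $K$ vectors in $\{0,1\}^D$. The question is whether one can pick a vector from each list so that in every coordinate at least one picked vector is $0$.

\begin{hypo}[$k$-OV Hypothesis]
For no $\eps>0$ can $k$-OV be solved in time $\Oh(K^{k-\eps}\poly(D))$.
\end{hypo}

SETH implies this hypothesis for every $k\ge2$~\cite{Wil05}. Lower bounds for randomized algorithms use the randomized versions of the hypotheses.

\subsection{Geometric tools}\label{sec:tools}

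To \emph{subdivide} an open set means to give disjoint open subsets whose closures cover it.

\paragraph{Nets and approximations.}
Let $L$ be a finite set with a family of subsets, called ranges. Suppose that elements and ranges are described by constantly many reals, and that membership is a fixed semialgebraic condition.
\begin{enumerate}[label=(\alph*)]
\item For $\rho\ge2$, a sample of $\Oh(\rho\log\rho)$ independent uniform elements of $L$ hits, with probability at least $2/3$, all ranges with more than $|L|/(2\rho)$ elements~\cite{HW87}.
\item For every constant $r$, one can compute deterministically in time $\Oh(|L|)$ a \emph{$(1/r)$-approximation} of constant size. This is a set $A\subseteq L$ such that the fractions of $A$ and of $L$ contained in any range differ by at most $1/r$~\cite{Mat95,CM96}.
\end{enumerate}

\paragraph{Cuttings.}
Given $k$ hyperplanes in $\RR^{d+1}$ and a constant $\rho$, any open simplex can be subdivided in time $\Oh(k)$ into $\Oh(\rho^{d+1})$ open simplices, each met by at most $k/\rho$ of the hyperplanes~\cite{Cha93}.

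\paragraph{Parametric search.}
Suppose that an oracle decides in time $T$ whether $\delta^*<\delta$. Consider tests depending on $\delta$ whose outcomes change only at $\Oh(1)$ values of $\delta$, computable in constant time. Then $M$ independent tests, or the sorting of $M$ items whose comparisons are such tests, can be resolved in time $\Oh((M+T)\log M)$~\cite{Meg83,Col87}. Here resolving means shrinking an interval $[\delta^-,\delta^+)\ni\delta^*$ until all outcomes are known and constant on its interior.

\section{Algorithm: Reduction to Grid Reachability}\label{sec:algo}

A \emph{terminal set} is a subset of $G$ that contains both corners. This section uses grid reachability only through the following lemma, proved in Section~\ref{sec:ds}.

\begin{lem}[Grid reachability data structure]\label{lem:ds}
For $X\subseteq G$ and a terminal set $\term$ of size $k$, there is a data structure of size $\Oh(k)$, called a \emph{sketch of $(X,\term)$}, with the following operations.
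\begin{enumerate}[label=\roman*)]
\item (Construction:) A sketch of $(\emptyset,G)$ can be built in time $\Oh(N\log N)$.
\item (Update:) From a sketch of $(X,\term)$, a set $Y\subseteq\term$, and a terminal set $\term'\subseteq\term$, a sketch of $(X\cup Y,\term')$ can be computed in time $\Oh(k\log k)$. The old sketch is left intact.
\item (Query:) A sketch of $(X,\term)$ tells in constant time whether $X$ is passable.
\end{enumerate}
\end{lem}

The sets $X$ and $\term$ may overlap. The cost of an update depends neither on $N$ nor on $|X|$.

\subsection{Solving Offline Dynamic Grid Reachability}

Theorem~\ref{thm:offline} is the case $X=\emptyset$, $\term=G$ of the next lemma.

\begin{lem}\label{lem:offline}
Suppose we are given a sketch of $(X,\term)$ with $|\term|=k$, a set $Y_0\subseteq\term$, and $U$ insertions and deletions of terminals that turn $Y_0$ successively into $Y_1,\dots,Y_U$. In time $\Oh(k\log k+U\log^2k)$ we can decide for all $0\le\ell\le U$ whether $X\cup Y_\ell$ is passable.
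\end{lem}

\begin{proof}
Any single $\ell$ can be handled by one sketch update and one query. We do this for $\ell=0$. We cut the remaining sequence into chunks of $k$ changes and start each chunk from the given sketch, so we may assume $U\le k$.

If $U=1$, we handle $\ell=1$ directly. If $U>1$, let $\term'$ consist of the corners and the positions that are inserted or deleted, and let $X'=X\cup(Y_0\setminus\term')$. Then
\[
X\cup Y_\ell=X'\cup(Y_\ell\cap\term')\qquad\text{for all }\ell.
\]
We compute a sketch of $(X',\term')$ and recurse with it on the two halves of the sequence. The initial sets for the halves are $Y_0\cap\term'$ and $Y_{\lfloor U/2\rfloor}\cap\term'$.

The first call takes time $\Oh(k\log k)$. Every other call with $U'$ changes receives $\Oh(U')$ terminals and takes time $\Oh(U'\log k)$, excluding recursion. So each of the $\Oh(\log k)$ further levels takes time $\Oh(U\log k)$.
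\end{proof}

\subsection{The Decision Problem}

We solve a slightly more general problem, which is stable under the reductions below. A function on $\RR^d$ is \emph{spherical} if it has the form $g(\tau)=\alpha\|\tau\|^2+\langle\beta,\tau\rangle+\gamma$, where any of the coefficients may vanish.

\begin{problem}[Feasible Point]
The input is a sketch of $(X,\term)$ and a list of $k\ge|\term|-2$ \emph{constraints} $(c,g)$, with $c\in\term$ and $g$ spherical on $\RR^d$. A position may carry several constraints. A constraint is \emph{satisfied} at $\tau$ if $g(\tau)<0$. A traversal is \emph{free} at $\tau$ if it avoids $X$ and all constraints of its positions are satisfied at $\tau$. Decide whether there is a \emph{feasible} point, that is, a point at which some traversal is free.
\end{problem}

For $\delta>0$, we have $\delta^*<\delta$ if and only if the instance
\begin{equation}\label{eq:instance}
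X=\emptyset,\qquad \term=G,\qquad \text{constraints }\big(c,\ \|\tau-q_c\|^2-\delta^2\big)\text{ for }c\in G
\end{equation}
has a feasible point.

\begin{lem}\label{lem:decision}
Feasible Point can be solved deterministically in time $\Oh(T_d(k))$, where $T_1(k)=k\log^2k$ and $T_d(k)=k^d$ for $d\ge2$.
\end{lem}

All inequalities are strict, so the feasible points form an open set. This is what makes degenerate inputs harmless.

Call a constraint \emph{proper} if its function $g$ takes both signs. Its zero set $Z(g)$ is then a hyperplane or a sphere of positive radius. Any other $g$ is either nonnegative everywhere or negative except in at most one point. We \emph{normalize} an instance by replacing such functions by the constants $1$ and $-1$, respectively. By openness, this does not change the answer. We now prove Lemma~\ref{lem:decision} for normalized instances.

\paragraph{The line.}
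Sort the at most $2k$ roots and sweep from left to right, counting for each position its unsatisfied constraints. Each root causes at most one change to the set of positions with a positive count. Apply Lemma~\ref{lem:offline} and read off the answers for the open intervals into which the roots cut the line. This takes time $\Oh(k\log^2k)$.

\paragraph{The plane.}
We first block the positions carrying the constant $1$ and discard all constant constraints. Each remaining constraint has a \emph{curve} $Z(g)$, which is a line or a circle. Different constraints may have the same curve. A \emph{trapezoid} is a set
\[
\{(\tau_1,\tau_2):\ \xi_1<\tau_1<\xi_2,\ \varphi_1(\tau_1)<\tau_2<\varphi_2(\tau_1)\},
\]
where the graphs of $\varphi_1,\varphi_2$ are arcs of lines or circles, and any of the four bounds may be infinite. For a trapezoid $\Delta$, let $L_\Delta$ be the list of constraints whose curves meet $\Delta$. Call two constraints \emph{crossing in $\Delta$} if their curves are distinct and intersect in $\Delta$, and let $\chi(\Delta)$ count the ordered crossing pairs.

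We build a hierarchical cutting by the method of Chazelle~\cite{Cha93}, which Wang~\cite{Wan23} adapted to unit circles. We include the argument because our curves are more general and may be degenerate.

\begin{claim}\label{cl:refine}
There is an absolute constant $C_0$ such that for every constant $\rho\ge2$ the following holds with some $r=\Oh(\rho\log\rho)$. Given $\Delta$ and $L=L_\Delta\neq\emptyset$, we can subdivide $\Delta$ in time $\Oh(|L|)$ into at most $C_0\big(r+r^2\chi(\Delta)/|L|^2\big)$ trapezoids $\Delta'$ with $|L_{\Delta'}|\le|L|/\rho$.
\end{claim}

\begin{proof}
Let $r\ge2\rho$ be a sample size for which (a) in Section~\ref{sec:tools} holds. We use two kinds of ranges on $L$: the constraints whose curves meet a given trapezoid, and those whose curves differ from a given line or circle and intersect it in $\Delta$. Compute a $(1/r)$-approximation $A$ for these ranges. Passing from $L\times L$ to $A\times L$ and then to $A\times A$ shows that the fraction of crossing pairs in $A\times A$ is at most $\chi(\Delta)/|L|^2+2/r$.

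Draw $r$ independent elements of $A$. By Markov's inequality, with probability at least $1/2$ the sample has at most $2r^2\chi(\Delta)/|L|^2+4r$ crossing pairs. The vertical decomposition of the sampled curves inside $\Delta$ then has $\Oh(r+r^2\chi(\Delta)/|L|^2)$ trapezoids, because each curve has $\Oh(1)$ pieces in $\Delta$ and each crossing pair gives at most two vertices. With probability at least $2/3$, each of these trapezoids is met by at most a $1/(2\rho)$ fraction of $A$. It is then met by at most a $1/(2\rho)+1/r\le1/\rho$ fraction of $L$.

Hence some sample has both properties. We try all $|A|^r=\Oh(1)$ samples and keep the smallest decomposition in which all lists have size at most $|L|/\rho$.
\end{proof}

Fix $\rho$ so large that $C_0r\le\rho^2/2$, and put $k_i=k/\rho^i$. We build a tree whose level $i$ subdivides the plane into trapezoids with $|L_\Delta|\le k_i$. Level $0$ is the whole plane. A trapezoid on level $i$ with $|L_\Delta|\le k_{i+1}$ is its own only child. Every other trapezoid is subdivided by Claim~\ref{cl:refine} into $\Oh(1)$ children. We stop at the first level with $k_i<1$.

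Two distinct curves share at most two points, so the values $\chi(\Delta)$ on one level sum to at most $2k^2$. The number $s_i$ of trapezoids on level $i$ therefore satisfies
\[
s_{i+1}\le C_0r\,s_i+C_0r^2\,\frac{2k^2}{k_{i+1}^2}\le\frac{\rho^2}{2}\,s_i+2C_0r^2\rho^{2i+2},
\]
which gives $s_i=\Oh(\rho^{2i})=\Oh(k^2/k_i^2)$.

A constraint outside $L_\Delta$ has constant sign on $\Delta$. Let $X_\Delta$ consist of $X$ and the positions of those constraints outside $L_\Delta$ that are unsatisfied on $\Delta$. Let $\term_\Delta$ consist of the corners and the positions occurring in $L_\Delta$. For a child $\Delta'$ of $\Delta$ we have $\term_{\Delta'}\subseteq\term_\Delta$, and $X_{\Delta'}$ arises from $X_\Delta$ by adding positions of $\term_\Delta$, which we find by scanning $L_\Delta$. So one update turns a sketch of $(X_\Delta,\term_\Delta)$ into a sketch of $(X_{\Delta'},\term_{\Delta'})$.

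At a leaf, $L_\Delta$ is empty, and the points of $\Delta$ are feasible if and only if $X_\Delta$ is passable. As the feasible set is open, it is nonempty if and only if it meets a leaf. The total time is
\[
\sum_i\Oh\Big(\frac{k^2}{k_i^2}\,(k_i+2)\log(k_i+2)\Big)=\Oh(k^2),
\]
since the $k_i$ form a geometric progression bounded below by $1/\rho$.

\paragraph{Higher dimensions.}
The following reduction works for every $d\ge2$. Let $I$ be a normalized instance and $g$ the function of a proper constraint. If $Z(g)$ is a hyperplane, parametrize it by an isometry $\phi\colon\RR^{d-1}\to Z(g)$. If it is a sphere with center $p$ and radius $R$, parametrize it, except for one \emph{pole}, by
\[
\phi(u)=p+R\cdot\frac{(2u,\ \|u\|^2-1)}{\|u\|^2+1}.
\]
Let $h$ be spherical. In the first case, $h\circ\phi$ is spherical. In the second case, $h$ agrees on $Z(g)$ with an affine function, so $(\|u\|^2+1)\,h(\phi(u))$ is spherical. Either way we obtain a spherical function $h_g$ on $\RR^{d-1}$ with the same sign as $h\circ\phi$.

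Define an instance $I_g$ in $\RR^{d-1}$ with the same sketch. A function $h=\lambda g$ with $\lambda\in\RR$ is replaced by the constant $-\lambda$, and every other function $h$ by $h_g$.

\begin{claim}\label{cl:reduce}
The instance $I$ has a feasible point if and only if at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item some traversal avoids $X$ and carries only constraints equal to the constant $-1$;
\item for some proper constraint $(c,g)$, the instance $I_g$ has a feasible point.
\end{enumerate}
\end{claim}

\begin{proof}
In case (i) all points are feasible. In case (ii), let $P$ be free at $u$ in $I_g$. Each constraint of $P$ in $I$ is negative at $\phi(u)$ or is a positive multiple of $g$. So $P$ is free at every point that is close enough to $\phi(u)$ and has $g<0$.

Conversely, let $P$ be free at some point, and suppose (i) fails. Then $P$ carries a proper constraint, with function $g_0$ say. Let $E$ consist of the poles and all points lying on two distinct zero sets. Its dimension is at most $d-2$. Choose $p_0\notin E$ with $g_0(p_0)>0$. The lines joining $p_0$ to $E$ cover a set of dimension at most $d-1$. So there is a point $p_1$ at which $P$ is free and for which the segment $p_1p_0$ misses $E$.

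Walk from $p_1$ to $p_0$, and let $z$ be the first point at which a function $g$ of a constraint of $P$ vanishes. Any such function $h$ that vanishes at $z$ has $Z(h)=Z(g)$, because $z\notin E$. Hence $h=\lambda g$, and $\lambda>0$ since both are negative at $p_1$. All other functions of constraints of $P$ are negative at $z$. Thus $P$ is free at $\phi^{-1}(z)$ in $I_g$.
\end{proof}

Condition (i) is checked by one update and one query. So an instance in dimension $d\ge3$ reduces, in time $\Oh(k^2)$, to at most $k$ instances in dimension $d-1$ with $k$ constraints each. Induction from the planar case completes the proof of Lemma~\ref{lem:decision}.

\subsection{From Decision to Optimization}

\paragraph{Deterministic algorithm.}
Apply normalization and Claim~\ref{cl:reduce} to the instance~\eqref{eq:instance} all the way down to dimension one, treating $\delta$ as an unknown. This produces $\Oh(N^{d-1})$ instances on the line. The final answer is determined by
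\begin{itemize}
\item a constant number of rounds of $\Oh(N^d)$ independent tests, namely sign and proportionality tests on coefficients and discriminants, and
\item the order of the roots, including equalities, in each instance on the line.
\end{itemize}
Every quantity involved is a semialgebraic function of $\delta$ of constant complexity, so parametric search applies. We start with the interval $[0,\infty)$ and use Lemma~\ref{lem:decision} as the oracle. We sort all $\Oh(N^d)$ roots in one list, ordered first by instance, and detect equal neighbors in one more round of tests.

In time $\Oh(T_d(N)\log N)$ this gives an interval $[\delta^-,\delta^+)\ni\delta^*$ on whose interior the answer to ``$\delta^*<\delta$?'' is constant. The answer is yes just below $\delta^+$, so it is yes on the whole interior. Therefore $\delta^*=\delta^-$.

\paragraph{Randomized algorithm.}
We use the technique of Chan~\cite{Chan99}. Let a point $(\tau,z)\in\RR^{d+1}$ stand for the translation $\tau$ and the squared threshold $f(\tau,z)=\|\tau\|^2+z$. Then
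\[
\|q_c-\tau\|^2<f(\tau,z)\iff z>\ell_c(\tau):=\|q_c\|^2-2\langle q_c,\tau\rangle .
\]
The graph of $\ell_c$ is a hyperplane $H_c$. Call $(\tau,z)$ \emph{good} if it lies strictly above $H_c$ for all positions $c$ of some traversal. Equivalently, $f(\tau,z)>\dF(\pi,\sigma+\tau)^2$. For an open simplex $\Delta$, let $w(\Delta)$ be the infimum of $f$ over its good points, with $\inf\emptyset=\infty$.

Let $R=\max_c\|q_c\|$. An optimal translation $\tau^*$ lies in the convex hull of the $q_c$, so $\|\tau^*\|\le R$. Also $\delta^*\le R$. Hence we can write down a bounded open simplex $\Delta_0$ containing $(\tau^*,(\delta^*)^2-\|\tau^*\|^2)$, and then $w(\Delta_0)=(\delta^*)^2$.

A \emph{subproblem} of size $k$ consists of an open simplex $\Delta$, the list of the $k$ positions whose hyperplanes meet $\Delta$, and a sketch of $(X_\Delta,\term_\Delta)$. Here $\term_\Delta$ consists of these positions and the corners, and $X_\Delta$ is the set of positions $c$ such that $\Delta$ lies below $H_c$. If $k=0$, then either all or no points of $\Delta$ are good, and we compute $w(\Delta)$ in constant time.

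\begin{claim}\label{cl:test}
For a subproblem of size $k$ and any $t\in\RR\cup\{\infty\}$, we can decide in time $\Oh(T_d(k+2))$ whether $w(\Delta)<t$.
\end{claim}

\begin{proof}
We eliminate $z$. Its strict upper bounds come from the upper facets of $\Delta$ and, if $t$ is finite, from $z<t-\|\tau\|^2$. Call them $u_1(\tau),\dots,u_s(\tau)$, where $s=\Oh(1)$. Its strict lower bounds come from the lower facets of $\Delta$ and from the functions $\ell_c$ of the listed positions on the traversal. A suitable $z$ exists if and only if $\tau$ satisfies the inequalities of the vertical facets and each lower bound is smaller than each upper bound.

So we give each listed position $c$ the constraints $\ell_c-u_1,\dots,\ell_c-u_s$. The $\Oh(1)$ conditions that involve no $\ell_c$ are attached to position $(1,1)$, which lies on every traversal. All these functions are spherical, and Lemma~\ref{lem:decision} applies.
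\end{proof}

To compute $w(\Delta)$ for $k>0$, subdivide $\Delta$ into $r=\Oh(\rho^{d+1})$ simplices $\Delta_1,\dots,\Delta_r$, each met by at most $k/\rho$ hyperplanes. The sketch of each is obtained by one update. The good points form an open set and $f$ is continuous, so $w(\Delta)=\min_iw(\Delta_i)$.

Set $t=\infty$ and go through the $\Delta_i$ in random order. Whenever Claim~\ref{cl:test} reports $w(\Delta_i)<t$, compute $w(\Delta_i)$ recursively and make it the new $t$. The $j$-th simplex in the order causes a recursive call with probability at most $1/j$. So we expect at most $1+\ln r$ calls, which is at most $\rho/2$ for a large constant $\rho$. The expected time $T(k)$ for subproblems of size at most $k$ thus satisfies
\[
T(k)\le\frac{\rho}{2}\,T(k/\rho)+\Oh(T_d(k+2)).
\]
As $T_d(k)/k$ is nondecreasing, we get $T(N)=\Oh(T_d(N))$. This proves Theorem~\ref{thm:upper}, given Lemma~\ref{lem:ds}.

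\section{Grid Reachability Data Structure}\label{sec:ds}

We now prove Lemma~\ref{lem:ds}. We express passability by a preorder, show that this preorder always has dimension at most two, and then define the sketch.

\subsection{Basic Structures and Definitions}

A \emph{preorder} is a reflexive and transitive relation. A \emph{realizer} of a preorder $\preceq$ on a set $W$ is a pair of maps $x,y\colon W\to\mathbb{Z}$ with
\[
u\preceq v\iff x(u)\le x(v)\text{ and }y(u)\le y(v).
\]
A \emph{down-set} is a set $S$ such that $u\preceq v\in S$ implies $u\in S$.

For each position $c=(i,j)$ we introduce two elements $a_c=a_{i,j}$ and $b_c=b_{i,j}$. One may picture them as the faces of the grid graph to the upper left and to the lower right of $c$. For $\term\subseteq G$ let $W(\term)=\{a_c,b_c:c\in\term\}$. Assign the triples
\[
a_{i,j}\mapsto(i-1,\,-j,\,1),\qquad b_{i,j}\mapsto(i,\,1-j,\,0).
\]
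Let $x$ be the rank in the lexicographic order of the triples. Let $y$ be the rank in the lexicographic order after swapping the first two entries. These maps realize a partial order $\preceq$ on $W(G)$. It compares the first two entries componentwise and uses the third only when both agree. Explicitly,
\begin{align}
a_{i,j}\preceq a_{i',j'}\iff b_{i,j}\preceq b_{i',j'}&\iff i\le i'\text{ and }j\ge j',\label{eq:aa}\\
b_{i,j}\preceq a_{i',j'}&\iff i<i'\text{ and }j>j',\label{eq:ba}\\
a_{i,j}\preceq b_{i',j'}&\iff i\le i'+1,\ j\ge j'-1,\text{ and }(i,j)\ne(i'+1,j'-1).\label{eq:ab}
\end{align}
In particular, $a_c\preceq b_c$ for every $c$. For $X\subseteq G$, let $\preceq_X$ be the smallest preorder that contains $\preceq$ and satisfies $b_c\preceq_Xa_c$ for all $c\in X$.

\subsection{Reachability Characterization}

\begin{lem}\label{lem:char}
A set $X\subseteq G$ is passable if and only if there are no corners $c,c'$ with $b_c\preceq_Xa_{c'}$.
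\end{lem}

\begin{proof}
For each $i\in[n]$, a traversal $P$ visits the positions $(i,j)$ with $j$ in an interval $[\lo(i),\hi(i)]$. Traversals correspond exactly to the pairs of maps $\lo,\hi\colon[n]\to[m]$ with
\begin{equation}\label{eq:lohi}
\lo(1)=1,\qquad\hi(n)=m,\qquad\lo(i)\le\hi(i),\qquad\hi(i)\le\lo(i+1)\le\hi(i)+1,
\end{equation}
the last condition being required for $i<n$. Put
\[
S_P=\{a_{i,j}:j\ge\lo(i)\}\cup\{b_{i,j}:j>\hi(i)\}.
\]
Then $P$ visits $c$ if and only if $a_c\in S_P$ and $b_c\notin S_P$. Call a down-set of $\preceq$ a \emph{cut} if it contains $a_{1,1}$ and $a_{n,m}$ but neither $b_{1,1}$ nor $b_{n,m}$. We show that the sets $S_P$ are exactly the cuts.

\emph{Each $S_P$ is a cut.} The conditions at the corners are immediate. Closure under~\eqref{eq:aa} holds because $\lo$ and $\hi$ are nondecreasing. In~\eqref{eq:ba}, if $a_{i',j'}\in S_P$, then $j>j'\ge\lo(i')\ge\hi(i)$, so $b_{i,j}\in S_P$. In~\eqref{eq:ab}, let $b_{i',j'}\in S_P$. If $i\le i'$, then $j\ge j'-1\ge\hi(i')\ge\lo(i)$. If $i=i'+1$, then $j\ge j'\ge\hi(i')+1\ge\lo(i)$. In both cases $a_{i,j}\in S_P$.

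\emph{Each cut $S$ is some $S_P$.} By~\eqref{eq:aa}, we have $a_{i,m}\in S$ and $b_{i,1}\notin S$ for every $i$. So we can define
\[
\lo(i)=\min\{j:a_{i,j}\in S\},\qquad\hi(i)=\max\{j:b_{i,j}\notin S\}.
\]
Again by~\eqref{eq:aa}, $S$ is given by the formula for $S_P$. It remains to check~\eqref{eq:lohi}. The first two conditions hold because $a_{1,1}\in S$ and $b_{n,m}\notin S$. Let $h=\hi(i)$. The inequalities $\lo(i)\le h$ and $\lo(i+1)\le h+1$ are trivial if $h=m$. Otherwise $b_{i,h+1}\in S$, and they follow since $a_{i,h}$ and $a_{i+1,h+1}$ lie below $b_{i,h+1}$ by~\eqref{eq:ab}. Finally, $\lo(i+1)<h$ would give $b_{i,h}\preceq a_{i+1,\lo(i+1)}\in S$ by~\eqref{eq:ba}, contradicting $b_{i,h}\notin S$.

Now $P$ avoids $X$ if and only if $a_c\in S_P$ implies $b_c\in S_P$ for all $c\in X$. This says that $S_P$ is a down-set of $\preceq_X$. Hence $X$ is passable if and only if some down-set of $\preceq_X$ is a cut. It suffices to examine the smallest down-set of $\preceq_X$ containing $a_{1,1}$ and $a_{n,m}$, which gives the lemma.
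\end{proof}

\subsection{Reversing Comparabilities}

The next lemma is the heart of the paper. It does not refer to the grid.

\begin{lem}\label{lem:reverse}
Let $(x,y)$ be a realizer of a preorder $\preceq$ on a finite set $W$, and let $E$ be a set of pairs $(u,v)$ with $u\preceq v$. Let $\sqsubseteq$ be the smallest preorder that contains $\preceq$ and satisfies $v\sqsubseteq u$ for all $(u,v)\in E$. Then $\sqsubseteq$ has a realizer with values in $[|W|]$, and one can be computed in time $\Oh(|W|\log|W|+|E|)$.
\end{lem}

\begin{proof}
\emph{Existence.} Write $u\lhd v$ if $x(u)<x(v)$ and $y(u)>y(v)$. This relation is transitive. Two elements are $\preceq$-incomparable if and only if they are related by $\lhd$ in one of the two directions. We claim:
\begin{equation}\label{eq:side}
\text{if $u\sqsubseteq w$ and $v$ is $\sqsubseteq$-incomparable to both $u$ and $w$, then}\quad u\lhd v\iff w\lhd v.
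\end{equation}
To see this, take a chain $u=z_0\sqsubseteq z_1\sqsubseteq\dots\sqsubseteq z_s=w$ in which each step is a relation of $\preceq$ or a reversed pair of $E$. In both cases $z_i$ and $z_{i+1}$ are $\preceq$-comparable. No $z_i$ is $\sqsubseteq$-comparable to $v$, as otherwise $u\sqsubseteq v$ or $v\sqsubseteq w$. So each $z_i$ satisfies $z_i\lhd v$ or $v\lhd z_i$. If $z_i$ and $z_{i+1}$ were on different sides of $v$, they would be related by $\lhd$ and hence be $\preceq$-incomparable. Thus all $z_i$ are on the same side, proving~\eqref{eq:side}.

Group elements with $u\sqsubseteq v\sqsubseteq u$ into \emph{classes}, and let $\sqsubset$ be the induced strict order on classes. For incomparable classes $C,C'$, write $C\blacktriangleleft C'$ if $u\lhd v$ for $u\in C$ and $v\in C'$. By~\eqref{eq:side}, this does not depend on the representatives. The relation $\blacktriangleleft$ is transitive. Indeed, let $C\blacktriangleleft C'\blacktriangleleft C''$, with representatives $u\lhd v\lhd w$. Then $u$ and $w$ lie on different sides of $v$. So they are $\sqsubseteq$-incomparable by~\eqref{eq:side}, and $u\lhd w$.

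As in~\cite{DM41}, let $<_1$ be the union of $\sqsubset$ and $\blacktriangleleft$, and let $<_2$ be the union of $\sqsubset$ and the reverse of $\blacktriangleleft$. Each relates any two distinct classes in exactly one direction. Neither has a directed triangle: two of its edges would be of the same kind, and transitivity of that kind would contradict the third edge. So both are linear orders. They agree precisely on the comparable pairs. Hence the ranks of the classes in $<_1$ and $<_2$ form a realizer of $\sqsubseteq$.

\emph{Computation.} We first build a digraph of size $\Oh(|W|\log|W|)$ on $W$ and some auxiliary nodes, in which $u\in W$ reaches $v\in W$ if and only if $u\preceq v$. Sort $W$ lexicographically by $(x,y)$, and join consecutive elements with equal coordinates in both directions. Split the list into a first half $W_1$ and a second half $W_2$. Create a directed path of auxiliary copies of all elements in increasing order of $y$, with $W_1$ first in case of ties. Add an arc from each element of $W_1$ to its copy, and to each element of $W_2$ from its copy. This path leads from $u\in W_1$ to $v\in W_2$ exactly if $y(u)\le y(v)$, that is, if $u\preceq v$. Recurse on both halves. The orders by $y$ are obtained by merging, so the construction takes time $\Oh(|W|\log|W|)$.

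Add the arc $v\to u$ for each $(u,v)\in E$. Reachability on $W$ is now $\sqsubseteq$. Contract the strongly connected components in linear time. Call a node of the resulting acyclic graph \emph{real} if it contains an element of $W$, and fix such an element as its representative. The real nodes are the classes.

We now delete sources one at a time. If there is a source that is not real, we delete it. Otherwise we delete the source whose representative has the smallest $x$. At such a moment the sources are exactly the $\sqsubset$-minimal remaining classes. Indeed, every remaining node is reachable from a source, and a path that starts at a remaining node contains no deleted node. The $<_1$-first remaining class is minimal and precedes every other minimal class in $\blacktriangleleft$. So it is the one with the smallest $x$, and the classes are deleted in the order $<_1$.

Using $y$ in place of $x$ yields $<_2$. Only the at most $|W|$ real nodes pass through a priority queue, so the time bound follows.
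\end{proof}

\subsection{Construction, Updates, and Queries}

\begin{proof}[Proof of Lemma~\ref{lem:ds}]
A sketch of $(X,\term)$ is a realizer of the restriction of $\preceq_X$ to $W(\term)$, stored as a list that begins with the elements of the corners. Since $a_c\preceq b_c$ for all $c$, Lemma~\ref{lem:reverse} shows that a sketch always exists.

For the construction, we sort the triples that define $\preceq$. For a query, Lemma~\ref{lem:char} requires four comparisons among the elements of the corners.

For an update, apply Lemma~\ref{lem:reverse} to the given realizer on $W(\term)$ with $E=\{(a_c,b_c):c\in Y\}$. The resulting preorder $\sqsubseteq$ is clearly contained in $\preceq_{X\cup Y}$. Conversely, let $u,v\in W(\term)$ with $u\preceq_{X\cup Y}v$. Then $u$ is joined to $v$ by a chain that alternates between relations of $\preceq_X$ and steps from $b_c$ to $a_c$ with $c\in Y$. All elements of this chain lie in $W(\term)$, because $Y\subseteq\term$. So $u\sqsubseteq v$. We have therefore computed a sketch of $(X\cup Y,\term)$, in time $\Oh(k\log k)$. Discarding the elements outside $W(\term')$ finishes the update.
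\end{proof}

\section{Conditional Lower Bound}\label{sec:lower}

Fix $d\ge2$. We reduce from $2d$-OV with lists of two sizes. The odd-numbered lists have $K$ vectors and the even-numbered lists have $K'$ vectors. Vectors are indexed from $0$, and $H=KK'$. The overall plan is that of~\cite{BKN21}.

Let $e_1,\dots,e_d$ be the standard basis. We use the constants
\[
\lambda=\frac1{20d},\qquad\kappa=\frac{\lambda}{100},\qquad\mu=\frac{\lambda}{10d},
\]
and the linearly independent unit vectors
\[
w_1=e_1,\qquad w_i=\frac{1-\kappa^2}{1+\kappa^2}\,e_1+\frac{2\kappa}{1+\kappa^2}\,e_i\quad(2\le i\le d).
\]
They satisfy $\|w_i-e_1\|\le2\kappa$. Let $C=C(d)$ be an integer with $\|\tau\|\le C\max_i|\langle w_i,\tau\rangle|$ for all $\tau$. Put
\[
\eta=\frac{\mu}{(C+1)^2H^2},\qquad\delta=10+\frac{\eta}{4}.
\]
Then
\begin{equation}\label{eq:eta}
(C+1)\eta H\le\mu\le\lambda/10\qquad\text{and}\qquad\big((C+1)\eta H\big)^2\le\eta.
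\end{equation}
A choice of indices $u_i$ in $V_{2i-1}$ and $v_i$ in $V_{2i}$, for $i\in[d]$, is encoded by the \emph{canonical translation} $\tau$ with $\langle w_i,\tau\rangle=\eta(u_i+Kv_i)$ for all $i$. It has $\|\tau\|\le C\eta H\le\mu$. We call a translation \emph{short} if $\|\tau\|\le\lambda/5$. For a given $\tau$, a vertex $p$ of $\pi$ is \emph{near} a vertex $q$ of $\sigma$ if $\|p-q-\tau\|\le\delta$.

\paragraph{Translation Gadget.}
Let $\pi^{(0)}$ consist of the origin, and let $\sigma^{(0)}$ list the $2d$ points $\pm(10-\mu)e_i$.

\begin{lem}\label{lem:trans}
Every canonical $\tau$ satisfies $\dF(\pi^{(0)},\sigma^{(0)}+\tau)\le\delta$, and every $\tau$ satisfying this inequality is short.
\end{lem}

\begin{proof}
The first part follows from $\|\tau\|\le\mu$. For the second, the inequality implies $10-\mu+|\tau_i|\le\delta$ for each $i$. So $|\tau_i|\le2\mu$ and $\|\tau\|\le2\mu\sqrt d\le\lambda/5$.
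\end{proof}

\paragraph{Equality Gadget.}
For a \emph{type} $\theta\in[2d]$, write $w=w_{\lceil\theta/2\rceil}$. For $0\le u<K$ and $0\le v<K'$, define
\begin{align*}
A(\theta,u)&=6e_2+5w+\lambda\theta e_1+\eta u\,w,&
B(\theta,v)&=6e_2-5w+\lambda\theta e_1-\eta Kv\,w,\\
A'(\theta,u)&=-6e_2-5w+\lambda\theta e_1+\eta u\,w,&
B'(\theta,v)&=-6e_2+5w+\lambda\theta e_1-\eta Kv\,w.
\end{align*}
The points $A,A'$ will be vertices of $\pi$, and $B,B'$ vertices of $\sigma$. We say that $(\theta,u)$ \emph{matches} $(\theta',v)$ if $A(\theta,u)$ is near $B(\theta',v)$ and $A'(\theta,u)$ is near $B'(\theta',v)$.

\begin{lem}\label{lem:eq}
Let $\theta\in[2d]$ and $w=w_{\lceil\theta/2\rceil}$.
\begin{enumerate}[label=(\roman*)]
\item If $\tau$ is canonical and $\langle w,\tau\rangle=\eta(u+Kv)$, then $(\theta,u)$ matches $(\theta,v)$.
\item If $\tau$ is short and $(\theta,u)$ matches $(\theta',v)$, then $\theta'=\theta$ and $|\langle w,\tau\rangle-\eta(u+Kv)|\le\eta/4$.
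\end{enumerate}
\end{lem}

\begin{proof}
For equal types, the two difference vectors are
\[
A-B-\tau=10w+\zeta,\qquad A'-B'-\tau=-10w+\zeta,\qquad\text{where }\zeta=\eta(u+Kv)w-\tau.
\]
In (i), $\zeta$ is orthogonal to $w$ and $\|\zeta\|\le(C+1)\eta H$. By~\eqref{eq:eta}, both squared norms are at most $100+\eta\le\delta^2$.

In (ii), the first coordinates of the two difference vectors are $\pm10+\lambda(\theta-\theta')$, up to an error of at most $20\kappa+\eta H+\|\tau\|\le\lambda/2$. If $\theta\ne\theta'$, one of them has absolute value at least $10+\lambda/2>\delta$. So $\theta=\theta'$. Projecting both vectors onto $w$ now gives $10+|\langle w,\zeta\rangle|\le\delta$, which is the claimed bound.
\end{proof}

\paragraph{OR Gadget.}
We simplify the gadgets of~\cite{Bri14,BKN21}. In the plane spanned by $e_1$ and $e_2$, let
\[
s=(-1,1),\quad t=(1,-1),\quad o=(0,0),\quad s^*=(-7,7),\quad t^*=(7,-7).
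\]
Fix a coordinate $j\in[D]$. Let $\mathcal{A}_j$ contain all pairs $(\theta,u)$, except those where $\theta$ is odd and vector $u$ of $V_\theta$ has a $1$ in coordinate $j$. Let $\mathcal{B}_j$ contain all pairs $(\theta,v)$, except those where $\theta$ is even and vector $v$ of $V_\theta$ has a $1$ in coordinate $j$. Both sets are nonempty. With $\circ$ and $\bigcirc$ denoting concatenation, define
\begin{align*}
\pi^{(j)}&=\mathop{\bigcirc}_{(\theta,u)\in\mathcal{A}_j}\big(s,\ A(\theta,u),\ A'(\theta,u),\ t\big),\\
\sigma^{(j)}&=(o,s^*)\circ\mathop{\bigcirc}_{(\theta,v)\in\mathcal{B}_j}\big(B(\theta,v),\ B'(\theta,v)\big)\circ(t^*,o).
\end{align*}

\begin{lem}\label{lem:or}
For short $\tau$, we have $\dF(\pi^{(j)},\sigma^{(j)}+\tau)\le\delta$ if and only if some element of $\mathcal{A}_j$ matches some element of $\mathcal{B}_j$.
\end{lem}

\begin{proof}
The points of the form $A,A',B,B'$ lie within distance $10\kappa+2d\lambda+\eta H<1/5$ of $(5,6)$, $(-5,-6)$, $(-5,6)$, $(5,-6)$, respectively. For these idealized points and $\tau=0$, the squared distances are
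\[
\begin{array}{c|ccccc}
 & o & s^* & B & B' & t^*\\\hline
s & 2 & 72 & 41 & 85 & 128\\
A & 61 & 145 & 100 & 144 & 173\\
A' & 61 & 173 & 144 & 100 & 145\\
t & 2 & 128 & 85 & 41 & 72
\end{array}
\]
The true distances differ from the idealized ones by less than $1/2$. Hence pairs with an entry at most $85$ are near, and pairs with an entry at least $128$ are not.

Suppose that a pair $A,A'$ matches a pair $B,B'$. While $\sigma^{(j)}$ waits at its first vertex $o$, advance $\pi^{(j)}$ to the copy of $s$ preceding $A$. Then advance $\sigma^{(j)}$ to the vertex preceding $B$. Take three simultaneous steps, through $(A,B)$ and $(A',B')$, so that $\pi^{(j)}$ arrives at $t$. Advance $\sigma^{(j)}$ to its last vertex $o$, and then finish $\pi^{(j)}$. All visited pairs are near.

Conversely, take a traversal that visits only near pairs. It pairs $s^*$ with a copy of $s$, and later $t^*$ with a copy of $t$. In between it passes the vertices $A,A'$ that follow this copy of $s$. So these are paired only with vertices from $s^*$ to $t^*$. Among those, $A$ can be near only vertices of the form $B$, and $A'$ only vertices of the form $B'$. The step from $A$ to $A'$ must therefore also advance $\sigma^{(j)}$, from some $B(\theta',v)$ to its successor $B'(\theta',v)$. This is a match.
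\end{proof}

\paragraph{Final Curves.}
Let $\pi$ be the concatenation of the curves $\pi^{(j)}+100j\,e_1$ for $j=0,\dots,D$, and define $\sigma$ in the same way. The lengths are $\Oh(DK)$ and $\Oh(DK')$.

\begin{lem}\label{lem:correct}
We have $\min_\tau\dF(\pi,\sigma+\tau)\le\delta$ if and only if the $2d$-OV instance has a solution.
\end{lem}

\begin{proof}
Let $(u_i,v_i)_{i\in[d]}$ be a solution and $\tau$ its canonical translation. For each $j\in[D]$, the vector chosen from some list $V_\theta$ is $0$ in coordinate $j$. With $i=\lceil\theta/2\rceil$ we then have $(\theta,u_i)\in\mathcal{A}_j$ and $(\theta,v_i)\in\mathcal{B}_j$, and they match by Lemma~\ref{lem:eq}. By Lemmas~\ref{lem:trans} and~\ref{lem:or}, all $D+1$ gadgets can be traversed within distance $\delta$. We join these traversals by simultaneous steps.

Conversely, let $\dF(\pi,\sigma+\tau)\le\delta$. The first vertices are near, so $\|\tau\|\le21$. Gadget $j$ lies within distance $10$ of $100j\,e_1$, so vertices of different gadgets are not near. Hence $\dF(\pi^{(j)},\sigma^{(j)}+\tau)\le\delta$ for every $j$, and $\tau$ is short by Lemma~\ref{lem:trans}.

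For each $i\in[d]$, at most one index pair $(u,v)$ satisfies $|\langle w_i,\tau\rangle-\eta(u+Kv)|\le\eta/4$. Let $(u_i,v_i)$ be this pair if it exists, and arbitrary otherwise. Consider $j\in[D]$. By Lemmas~\ref{lem:or} and~\ref{lem:eq}, there is a type $\theta$ with $(\theta,u_i)\in\mathcal{A}_j$ and $(\theta,v_i)\in\mathcal{B}_j$, where $i=\lceil\theta/2\rceil$. By the definition of these sets, the vector chosen from $V_\theta$ is $0$ in coordinate $j$. So the chosen vectors form a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that there is an $\Oh((nm)^{d-\eps})$-time algorithm, where without loss of generality $\eps\le1$. Take a $2d$-OV instance whose lists all have size $K$. Split each even-numbered list into groups of $K'=\lceil K^\nu\rceil$ vectors, filling the last group with repetitions. This gives $\Oh((K/K')^d)$ instances of the form above, and the original instance has a solution if and only if one of them does.

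For each of them we construct the curves, whose coordinates are rationals with $\Oh(\log(KD))$ bits. Repeating the last vertex of a curve does not change the distance. So we can pad the curves to lengths $n=\Oh(D^{1/\nu}K)$ and $m=\lceil n^\nu\rceil=\Oh(DK')$. By Lemma~\ref{lem:correct}, we solve $2d$-OV in time
\[
(K/K')^d\,(KK')^{d-\eps}\,\poly(D)\le K^{2d-\eps}\,\poly(D).\qedhere
\]
\end{proof}

\begin{rem}\label{rem:line}
Let $\pi,\sigma$ be curves in $[-R,R]\subseteq\RR$, let $\delta>0$, and put $L=R+10\delta$. Prepend $L$ to $\pi$, and prepend $L-\delta,L+\delta$ to $\sigma$. If the new curves have distance at most $\delta$ for a translation $\tau$, their first vertices force $0\le\tau\le2\delta$. New vertices are then near only new vertices, and pairing $L$ with $L+\delta+\tau$ forces $\tau=0$. So the new curves have distance at most $\delta$ under translation if and only if $\dF(\pi,\sigma)\le\delta$. The $n^{2-o(1)}$ lower bound of~\cite{BM16} therefore carries over to $d=1$.
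\end{rem}

\section{Conclusion}

Assuming SETH, the discrete \Fr\ distance under translation of curves of length $n$ in $\RR^d$ has time complexity $n^{2d\pm o(1)}$ for every fixed $d$. For $d\ge2$, expected time $\Oh(n^{2d})$ suffices. The upper bound rests on the fact that the obstructions to a monotone path form a two-dimensional order, whichever positions are blocked.

Several questions remain. (1) Our deterministic algorithm is slower than the randomized one by a logarithmic factor, which we do not know how to remove. (2) Sketches need to know their terminals in advance. Can grid reachability be maintained \emph{online} in polylogarithmic time? (3) Does a similar representation exist for reachability in general planar digraphs, as sought in~\cite{KW26}? (4) What is the right exponent for the continuous \Fr\ distance under translation?

\end{document}
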